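# The universal theory of C\*-algebras is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** No algorithm distinguishes polynomial equations that have an exact solution in unitary matrices from those that have no approximate solution, in operator norm, in any C\*-algebra. It follows that no locally universal C\*-algebra has a computable presentation, which settles a problem of Fox, Goldbring and Hart. It also follows that the universal theories of $\mathcal O_2$, $B(\ell^2)$ and the Calkin algebra are not computable. We further show that there is no enforceable C\*-algebra, and that existentially closed C\*-algebras need not be elementarily equivalent.

## 1. Introduction

Unital algebras are assumed nonzero. We write $\mathcal R$ for the hyperfinite II$_1$ factor, regarded as a C\*-algebra.

A *presentation* of a separable C\*-algebra is a generating sequence. Its *rational points* are the \*-polynomials in the generators with coefficients in $\mathbb Q(i)$. The presentation is *computable* if an algorithm approximates the norms of the rational points. An algebra is *locally universal* if every separable C\*-algebra embeds in its norm ultrapower. Its *universal theory is computable* if an algorithm approximates the values of its universal sentences, as in [GH1]. For a class of algebras, one takes the supremum of these values over the class.

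### Previous results

Fox, Goldbring and Hart [FGH] raised the problem of whether a locally universal C\*-algebra can have a computable presentation, and expected a negative answer.

The analogous problems with a trace are settled. Goldbring and Hart [GH1] deduced from MIP\* = RE that the tracial universal theory of $\mathcal R$ is not computable, with applications to certain monotracial C\*-algebras. Arulseelan and Manzoor [AM] deduced from Lin's MIP$^{co}$ = coRE that locally universal tracial von Neumann algebras and tracial C\*-algebras have no computable presentations. They noted that removing the trace appears to need a new approach.

In September 2026, OpenAI [OAI] answered Kirchberg's embedding problem negatively by showing that no nuclear algebra is locally universal. This excludes the natural candidate $\mathcal O_2$, but the proof depends on nuclearity. Ozawa [Oz] proved that $\mathcal R$ is not quasidiagonal.

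Goldbring [G] showed that $\mathcal O_2$ is the enforceable C\*-algebra if and only if Kirchberg's problem has a positive answer. So $\mathcal O_2$ is not enforceable, which leaves the question of whether some other algebra is. Whether existentially closed (e.c.) C\*-algebras can have different theories is recorded as an open problem in [GH2].

### New results

A Turing machine, run on the empty input, accepts, rejects, or runs forever.

**Theorem A.** There is an algorithm that assigns to each Turing machine $M$ an integer $n$ and an element $f_M\in\mathbb Z[F_n]$ with the following properties.

1. If $M$ accepts, then for every sufficiently large $N$ there is $U\in U(N)^n$ with $f_M(U)=0$.
2. If $M$ does not reject, then $f_M(U)=0$ for some tuple of unitaries in $\mathcal R$.
3. If $M$ rejects, then $\|f_M(U)\|\ge1$ for every tuple of unitaries in every unital C\*-algebra.

Thus $\inf_U\|f(U)\|$ is not computable from $f$, although $\sup_U\|f(U)\|$ is [FNT].

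**Theorem B.**

1. Every presentation of a locally universal C\*-algebra computes the halting problem. In particular, none is computable.
2. The universal theory of the class of all C\*-algebras is not computable. Neither is that of any C\*-algebra containing a copy of every $M_N(\mathbb C)$. Examples are $\mathcal O_2$, $\mathcal O_\infty$, $B(\ell^2)$ and the Calkin algebra.

**Theorem C.** There is a single $f\in\mathbb Z[F_n]$ that vanishes at a unitary tuple in $\mathcal R$, but satisfies $\|f(U)\|\ge1$ at every unitary tuple in every computably presented unital C\*-algebra. The nonzero finitely presented algebra $C^*(F_n)/(f)$ has no nonzero \*-homomorphism into any ultraproduct of computably presented C\*-algebras.

The cases of $\mathcal O_2$ and of matrix algebras recover the negative answer to Kirchberg's problem and the non-quasidiagonality of $\mathcal R$.

**Theorem D.** In the class of unital C\*-algebras:

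1. For every separable $B$, the property of not embedding in $B$ is generic and enforceable. Hence there is no enforceable C\*-algebra.
2. There are two separable e.c. C\*-algebras that are not elementarily equivalent.

### Method and credit

Lemma 6 resembles a consequence of the computable functional calculus of Eagle and McNicholl [EM]: in a computably presented algebra, a spectral projection cut out by a known gap is computable. One can therefore decide whether it is zero. We construct finitely many equations for which every approximate solution carries infinitely many such projections, with a noncomputable pattern of zeros.

The gaps come from property (T). We take from [OAI] the spectral test for a finite-dimensional representation inside an approximate representation of $\mathbb Z^3\rtimes SL_3(\mathbb Z)$, its independence of dimension, and its compatibility with induction. We reprove what we need.

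The new ingredients are a norm-stable test for whether a counter is zero (Lemma 2) and a simulation of arbitrary counter machines. The spectral gap removes the accumulated error after each step, so one fixed tolerance works for computations of any length. No quantum complexity theory is used. Theorems C and D are modelled on results of Miller [Mil] and Macintyre [Mac] for groups.

## 2. Representations as counters

Fix $k\ge2$ so large that every partial computable function is computed by a $k$-counter machine, effectively in an index for the function. Input and output use the first counter, and the other counters start and end at zero. Such a $k$ exists [Min].

Let $\Gamma=\mathbb Z^3\rtimes SL_3(\mathbb Z)$ and $G=\Gamma^k$. These groups are finitely presented and have property (T) [BHV]. We use the following notation.

- $T_i\cong\mathbb Z^3$ is the translation subgroup of the $i$th factor, and $t_i=(2,0,0)\in T_i$.
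- $\alpha_i:G\to G$ acts by $(v,g)\mapsto(2v,g)$ on the $i$th factor and fixes the others.
- $C_i=\{0,1\}^3\subset T_i$ is a set of left coset representatives for $\alpha_i(G)$.

Choose a finite symmetric generating set $S$ containing $1$ and all $t_i$, such that the relations $s\cdot s'=ss'$, for $s,s',ss'\in S$, present $G$. A large ball will do.

For each $g\in G$, fix a word in $S$ representing it, using one letter if $g\in S$. For a tuple of operators $u=(u_s)_{s\in S}$, let $u(g)$ be the value of that word. Put
$$h(u)=\frac1{2|S|}\sum_{s\in S}(u_s+u_s^*).$$
By property (T), and since $1\in S$, there is a rational $\kappa\in(0,1)$ such that, in every unitary representation, $h$ has norm at most $1-\kappa$ on the orthogonal complement of the invariant vectors.

Define tuples $D_iu$ and $I_iu$ as follows. Set $(D_iu)_s=u(\alpha_i(s))$. Let $(I_iu)_s$ be the $C_i\times C_i$ matrix whose $(c',c)$ entry is $u(g)$ when $sc=c'\alpha_i(g)$, and whose other entries are zero.

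Both operations preserve tuples of contractions. For a representation $\rho$, we have $D_i\rho=\rho\circ\alpha_i$, while $I_i\rho$ is induced from the representation $\rho\circ\alpha_i^{-1}$ of $\alpha_i(G)$.

A finite-dimensional unitary representation of $G$ has **level** $a\in\mathbb N^k$ if, for each $i$, every character of $T_i$ occurring in it has order exactly $2^{a_i+1}$. Let $\delta_i$ be the $i$th unit vector of $\mathbb N^k$.

**Lemma 1.** If $\rho$ has level $a$, then $I_i\rho$ has level $a+\delta_i$. If also $a_i>0$, then $D_i\rho$ has level $a-\delta_i$.

*Proof.* Neither operation changes the characters of $T_j$ for $j\ne i$. The characters of $T_i$ in $D_i\rho$ are the squares of those in $\rho$. For $v\in T_i$ we have $(I_i\rho)(2v)=1_8\otimes\rho(v)$. So if $\chi$ occurs in $I_i\rho$, then $\chi^2$ has the even order $2^{a_i+1}$, and $\chi$ has order $2^{a_i+2}$. ∎

We fix one representation of each level. Let $\pi_0$ be the representation of $\Gamma$ with a basis indexed by the seven characters of $\mathbb Z^3$ of order two. Translations act diagonally by these characters, and $SL_3(\mathbb Z)$ permutes the basis. Put $\pi_{n+1}=I\pi_n$, using the same induction for $\Gamma$, and take the outer tensor product
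$$\sigma_a=\pi_{a_1}\otimes\cdots\otimes\pi_{a_k}.$$
Then $\sigma_a$ has level $a$, and $I_i\sigma_a\cong\sigma_{a+\delta_i}$. The $\sigma_a(s)$ are signed permutation matrices, computable from $a$. Write $d_0=\dim\sigma_0=7^k$.

If $\rho$ has level $a$ and $a_i=0$, then $\rho(t_i)=1$. The next lemma certifies the opposite case, with a bound independent of the level.

**Lemma 2.** Fix an integer $L\ge2/\kappa$. If $\rho$ has level $a$ and $a_i>0$, there are self-adjoint contractions $Y_s$ such that
$$\operatorname{Re}\rho(t_i)+L\sum_{s\in S}\big(\rho(s)^*Y_s\rho(s)-Y_s\big)\le\tfrac12. \tag{1}$$

*Proof.* Let $\Omega$ be the set of characters of $T_i$ of order exactly $m=2^{a_i+1}\ge4$. These correspond to the unimodular vectors in $(\mathbb Z/m)^3$, so $G$ acts transitively on $\Omega$.

Put $F(\chi)=\operatorname{Re}\chi(t_i)$. The sum of $\chi(t_i)$ over all $\chi$ with $\chi^m=1$ is zero, and the sum over those with $\chi^{m/2}=1$ is nonnegative. Hence $\sum_\Omega F\le0$.

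For a probability vector $\mu$ on $\Omega$, let $b(\mu)=\sum_s\|s\mu-\mu\|_1$. Let $\xi=\sqrt\mu\in\ell^2(\Omega)$, and let $\xi_0$ be its projection onto the constants. The spectral gap gives
$$\kappa\|\xi-\xi_0\|^2\le\sum_s\|s\xi-\xi\|^2\le b(\mu).$$
Since $\langle F\xi_0,\xi_0\rangle\le0$ and $|F|\le1$,
$$\int F\,d\mu\le2\|\xi-\xi_0\|\le2\sqrt{b(\mu)/\kappa}\le\tfrac12+Lb(\mu).$$
Equivalently,
$$\max_\mu\ \min_{y\in[-1,1]^{S\times\Omega}}\int\Big(F(\chi)+L\sum_s\big(y_s(s\chi)-y_s(\chi)\big)\Big)\,d\mu(\chi)\le\tfrac12 .$$
By the finite-dimensional minimax theorem, some $y$ makes the integrand at most $1/2$ everywhere.

Let $Q_\chi$ be the projection onto the $\chi$-eigenspace of $\rho|_{T_i}$. Then $\rho(s)Q_\chi\rho(s)^*=Q_{s\chi}$, so $Y_s=\sum_\chi y_s(\chi)Q_\chi$ satisfies (1). ∎

## 3. Detecting a level

An **$\varepsilon$-representation** is a tuple of contractions $u=(u_s)_{s\in S}$ that satisfies
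$$u_su_{s'}=u_{ss'}\quad(s,s',ss'\in S),\qquad u_s^*=u_{s^{-1}} \tag{2}$$
up to $\varepsilon$ in norm. We do not require $u_1=1$. A $0$-representation is the direct sum of a unitary representation of $G$ and a zero tuple.

For a tuple of contractions $u$ in a C\*-algebra $A$, put $d=\dim\sigma_a$ and
$$h_a(u)=h\big((\sigma_a(s)\otimes u_s)_s\big)\in M_d(A).$$
We say that $a$ is **present** in $u$ if $\|h_a(u)\|>1-\kappa/2$.

Represent $A$ faithfully on $H$. For $V:\mathbb C^d\to H$, put
$$\Delta_a(V;u)=\max_s\|u_sV-V\sigma_a(s)\|_2,$$
where $\|\cdot\|_2$ is the unnormalized Hilbert–Schmidt norm.

**Lemma 3.**

(a) If $\Delta_a(V;u)<\frac\kappa2\|V\|_2$, then $a$ is present in $u$.

(b) For every $\eta>0$ there is $\varepsilon>0$, independent of $a$, with the following property. If $a$ is present in an $\varepsilon$-representation $u$, then $\|h_a(u)\|\ge1-\kappa/4$, and some $V$ satisfies $\|V\|_2=1$ and $\Delta_a(V;u)\le\eta$.

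*Proof.* Identify $\mathbb C^d\otimes H$ with the Hilbert–Schmidt maps $\mathbb C^d\to H$. Since $\sigma_a(s)$ is real orthogonal, $w_s=\sigma_a(s)\otimes u_s$ acts by $V\mapsto u_sV\sigma_a(s)^{-1}$. Therefore
$$\langle h_a(u)V,V\rangle\ge\|V\|_2^2-\Delta_a(V;u)\|V\|_2,$$
which proves (a).

For (b), let $\beta=\min(\kappa/4,\eta^2/(2|S|))$. We claim that, for small $\varepsilon$, no $\varepsilon$-representation $w$ satisfies both $\|h(w)\|>1-\kappa/2$ and $h(w)\le1-\beta$. Otherwise a norm ultraproduct gives a $0$-representation with $\|h\|\ge1-\kappa/2$ and $h\le1-\beta$. The second inequality excludes invariant vectors, so $\|h\|\le1-\kappa$. This is a contradiction.

The tuple $w_s=\sigma_a(s)\otimes u_s$ is an $\varepsilon$-representation for every $a$. If $a$ is present, the claim gives a unit vector $V$ with $\langle h(w)V,V\rangle>1-\beta$. Hence $\|h_a(u)\|\ge 1-\kappa/4$ and $\sum_s\|w_sV-V\|_2^2\le2|S|\beta\le\eta^2$. ∎

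## 4. The equations

A **counter graph** is a finite directed graph of out-degree at most two, with an initial vertex $q_0$ and a set of *forbidden* vertices. Each edge has a label $+_i$, $-_i$ or $0_i$. A *configuration* is a pair $(q,a)$, where $q$ is a vertex and $a\in\mathbb N^k$. An edge $q\to q'$ allows the following move from $(q,a)$.

| Label | Condition | New configuration |
|---|---|---|
| $+_i$ | none | $(q',a+\delta_i)$ |
| $-_i$ | $a_i>0$ | $(q',a-\delta_i)$ |
| $0_i$ | $a_i=0$ | $(q',a)$ |

A *run* is a finite, possibly empty, sequence of moves. A configuration is *safe* if no run from it ends at a forbidden vertex. Counter machines are counter graphs: a test-and-decrement instruction is a pair of edges labelled $0_i$ and $-_i$.

Suppose $\tilde u$ is an $S$-tuple of $r\times r$ matrices of polynomials, and $u'$ is an $S$-tuple of variables. The notation $\tilde u\prec m\cdot u'$ stands for the entrywise equations
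$$W\tilde u_s=(1_m\otimes u'_s)W\quad(s\in S),\qquad W^*W=\tilde u_1,$$
where $W$ is an $m\times r$ matrix of new variables.

Given a counter graph, take a variable $e$ and an $S$-tuple of variables $u^q$ for each vertex $q$. Impose the following equations.

**(R1)** Each $u^q$ satisfies (2). If $q$ is forbidden, then $u^q_s=0$ for all $s$.

**(R2)** $(\sigma_0(s)\otimes e^*e)_s\prec3d_0\cdot u^{q_0}$.

**(R3)** For an edge $q\to q'$ labelled $+_i$, impose $I_iu^q\prec32\cdot u^{q'}$.

**(R4)** For an edge $q\to q'$ labelled $0_i$ or $-_i$, take new $S$-tuples $v,w,y$ and a new variable $z$. Require that $v$ and $w$ satisfy (2), and that
$$v_1+w_1=u^q_1,\qquad v_1u^q_s=v_sv_1,\qquad w_1u^q_s=w_sw_1, \tag{3}$$
$$v_{t_i}=v_1, \tag{4}$$
$$w_1-w_{t_i}-w_{t_i}^*-2L\sum_s(w_s^*y_sw_s-y_s)=(3+4L|S|)\,z^*z. \tag{5}$$
If the label is $0_i$, also impose $v\prec32\cdot u^{q'}$. If it is $-_i$, impose $D_iw\prec32\cdot u^{q'}$.

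This yields a finite set $\mathcal E$ of integer \*-polynomials without constant terms, computable from the graph. For an assignment $x$ of contractions to all the variables, put
$$\operatorname{def}(x)=\max\Big(1-\|e\|,\ \max_{p\in\mathcal E}\|p(x)\|\Big).$$

## 5. Approximate solutions follow every run

**Proposition 4.** There is a rational $\varepsilon_0\in(0,1/2)$, independent of the graph, such that the following hold for every tuple of contractions $x$ in any C\*-algebra with $\operatorname{def}(x)\le\varepsilon_0$.

(a) If $(q,a)$ is reachable from $(q_0,0)$, then $a$ is present in $u^q$.

(b) If $a$ is present in $u^q$, then $(q,a)$ is safe and $\|h_a(u^q)\|\ge1-\kappa/4$.

The same $\varepsilon_0$ also satisfies:

(c) Let $u,u'$ be $\varepsilon_0$-representations. Suppose a contraction $W$ satisfies $\|W^*W-1\|\le\varepsilon_0$ and $\|Wu'_s-u_sW\|\le\varepsilon_0$ for all $s$. Then every level present in $u'$ is present in $u$.

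*Proof.* Let $\eta\in(0,1/2)$ be small, and choose a rational $\varepsilon_0\le\eta$ by Lemma 3(b). We write $\approx$ for equality up to $O(\eta)$, in Hilbert–Schmidt norm or in absolute value. All implied constants depend only on the data fixed in Section 2. They do not depend on the graph, the level or the algebra. We impose only finitely many smallness conditions on $\eta$.

Telescoping shows that, if the word chosen for $g$ has length $\ell$, then
$$\|u(g)V-V\sigma_a(g)\|_2\le\ell\,\Delta_a(V;u). \tag{6}$$
We use this only for a fixed finite set of elements $g$.

*Step 1: transport.* Consider one of the relations $\tilde u\prec m\cdot u'$ in $\mathcal E$. Suppose that
$$\tfrac16\le\|\tilde V\|_2\le3,\qquad\Delta_a(\tilde V;\tilde u)=O(\eta).$$
We claim that $a$ is present in $u'$.

The matrix $W$ has bounded size, hence bounded norm. We have $W^*W\tilde V\approx\tilde u_1\tilde V\approx\tilde V$, so $\|W\tilde V\|_2\ge1/7$ for small $\eta$. Also
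$$(1_m\otimes u'_s)W\tilde V\approx W\tilde u_s\tilde V\approx W\tilde V\sigma_a(s).$$
Thus one of the $m$ components $V'$ of $W\tilde V$ has $\|V'\|_2\ge1/(7\sqrt m)$ and $\Delta_a(V';u')=O(\eta)$. For small $\eta$, Lemma 3(a) proves the claim.

*Step 2: the initial configuration.* Since $1-\eta\le\|e\|\le1$, some unit vector $\xi$ has $\|e^*e\xi-\xi\|\le3\eta$. Apply Step 1 to (R2), with $\tilde V\zeta=d_0^{-1/2}\zeta\otimes\xi$. This shows that $0$ is present in $u^{q_0}$.

We next show that presence is preserved by moves. Suppose $a$ is present in $u^q$, and consider an edge $q\to q'$. By Lemma 3(b), choose $V$ with
$$\|V\|_2=1,\qquad\Delta_a(V;u^q)\le\eta.$$
This choice is made afresh at each move, so errors do not accumulate.

*Step 3: increment.* If the label is $+_i$, take $\tilde V=1_8\otimes V$. By (6),
$$(I_iu^q)_s\tilde V\approx\tilde V(I_i\sigma_a)(s).$$
Since $I_i\sigma_a\cong\sigma_{a+\delta_i}$, Step 1 shows that $a+\delta_i$ is present in $u^{q'}$.

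For the other two labels, put $V^0=v_1V$ and $V^+=w_1V$. Both have Hilbert–Schmidt norm at most one, and (3) gives
$$V^0+V^+\approx V,\qquad\Delta_a(V^0;v)\le2\eta,\qquad\Delta_a(V^+;w)\le2\eta.$$

*Step 4: zero test.* Suppose the label is $0_i$ and $a_i=0$. Define a positive functional on $B(H)$ by $\phi(b)=\operatorname{Tr}((V^+)^*bV^+)$. Since $\sigma_a(t_i)=1$,
$$\phi(w_1)\approx\phi(w_{t_i})\approx\phi(w_{t_i}^*)\approx\phi(1).$$
Moreover,
$$\phi(w_s^*y_sw_s)\approx\operatorname{Tr}\big(\sigma_a(s)^*(V^+)^*y_sV^+\sigma_a(s)\big)=\phi(y_s).$$
Applying $\phi$ to (5) gives $-\phi(1)\approx(3+4L|S|)\phi(z^*z)\ge0$. Hence $\|V^+\|_2^2=\phi(1)=O(\eta)$, and $\|V^0\|_2\ge1/2$ for small $\eta$. Step 1, with $\tilde V=V^0$, shows that $a$ is present in $u^{q'}$.

*Step 5: decrement.* Suppose the label is $-_i$ and $a_i>0$. Define a positive functional on $M_d(\mathbb C)$ by $\psi(b)=\operatorname{Tr}(V^0b(V^0)^*)$. By (4),
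$$V^0\sigma_a(t_i)\approx v_{t_i}V^0\approx v_1V^0\approx V^0,$$
so $\psi(\sigma_a(t_i))\approx\psi(1)$.

For $g=s^{-1}$ we have $V^0\sigma_a(s)^*\approx v_gV^0$ and $v_g^*v_gV^0\approx V^0$. Thus, for every contraction $Y$,
$$\psi(\sigma_a(s)^*Y\sigma_a(s))\approx\operatorname{Tr}\big(v_g^*v_gV^0Y(V^0)^*\big)\approx\psi(Y).$$
Apply $\psi$ to (1) for $\rho=\sigma_a$. This gives $\psi(1)\le\frac12\psi(1)+O(\eta)$. Hence $\|V^0\|_2^2=O(\eta)$, and $\|V^+\|_2\ge1/2$ for small $\eta$.

Put $a'=a-\delta_i$ and identify $\sigma_a$ with $I_i\sigma_{a'}$. For $c\in C_i$, let $J_c$ be the inclusion of the $c$th block. Let $J$ be the inclusion for the identity coset. By the definition of $I_i$,
$$\sigma_a(\alpha_i(s))J=J\sigma_{a'}(s),\qquad\sigma_a(c)J=J_c.$$
Set $\tilde V=V^+J$. By (6), we have $\Delta_{a'}(\tilde V;D_iw)=O(\eta)$ and $V^+J_c\approx w(c)\tilde V$. Therefore
$$\tfrac14\le\|V^+\|_2^2=\sum_c\|V^+J_c\|_2^2\le8\|\tilde V\|_2^2+O(\eta).$$
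For small $\eta$ this gives $\|\tilde V\|_2\ge1/6$. By Step 1, $a'$ is present in $u^{q'}$.

*Conclusion.* Induction along a run proves (a). At a forbidden vertex, $\|h_a(u^q)\|\le\eta<1-\kappa/2$, so no level is present. Together with preservation under moves and Lemma 3(b), this proves (b).

For (c), take $V$ for $u'$ from Lemma 3(b). Then $\|WV\|_2^2\ge1-\eta$ and $\Delta_a(WV;u)\le2\eta$, so Lemma 3(a) applies for small $\eta$. ∎

## 6. Exact solutions

**Proposition 5.** Suppose $(q_0,0)$ is safe.

(a) The system $\mathcal E$ has an exact solution by contractions in $\mathcal R$, with $e=1$. Given any safe configuration $(q,a)$, the solution can be chosen so that $a$ is present in $u^q$.

(b) If there are only finitely many runs from $(q_0,0)$, then $\mathcal E$ has an exact solution by contractions in $M_N(\mathbb C)$, with $e=1$, for every sufficiently large $N$.

*Proof.* Let $\mathcal F$ be $\mathcal R$ or $M_N(\mathbb C)$, with normalized trace $\tau$. The *multiplicity* of a \*-homomorphism $j:M_d\to M_r(\mathcal F)$ is $(\operatorname{Tr}\otimes\tau)(j(e_{11}))$.

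If $j':M_d\to M_m(\mathcal F)$ has multiplicity at least that of $j$, there is an $m\times r$ matrix $W$ over $\mathcal F$ with
$$W^*W=j(1),\qquad WW^*\le j'(1),\qquad Wj(b)=j'(b)W. \tag{7}$$
Indeed, choose a partial isometry $W_0$ from $j(e_{11})$ into $j'(e_{11})$, and take $W=\sum_lj'(e_{l1})W_0j(e_{1l})$.

Assign a representation $\rho_\gamma$ to each run $\gamma$ from $(q_0,0)$. Start with $\sigma_0$, and apply $I_i$, $D_i$ or the identity along edges labelled $+_i$, $-_i$ or $0_i$, respectively. By Lemma 1, the level of $\rho_\gamma$ is the final counter vector of $\gamma$. There are at most $2^\ell$ runs of length $\ell$, and each has $d_\gamma=\dim\rho_\gamma\le d_08^\ell$.

Put $m_\ell=1/(3d_0\,32^\ell)$. Then
$$\sum_\gamma d_\gamma m_{|\gamma|}\le\tfrac23.$$
In case (b), round each $m_\ell$ up to a multiple of $1/N$. The sum is then at most $1$ for large $N$. In both cases,
$$3d_0m_0\ge1,\qquad32m_{\ell+1}\ge m_\ell. \tag{8}$$

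We can therefore choose \*-homomorphisms $j_\gamma:M_{d_\gamma}\to\mathcal F$ of multiplicity $m_{|\gamma|}$, with mutually orthogonal ranges. Put
$$u^q_s=\sum_{\gamma\text{ ends at }q}j_\gamma(\rho_\gamma(s)).$$
This sum and those below are orthogonal sums, converging strongly. Condition (R1) holds because no run ends at a forbidden vertex.

For (R2), apply (7) to $b\mapsto b\otimes1$ and $1_{3d_0}\otimes j_\emptyset$, using (8).

For an edge as in (R4), let $v$ and $w$ be the parts of the sum defining $u^q$ whose final $i$th counter is zero and positive, respectively. Then (3) and (4) hold. Put $y_s=\sum j_\gamma(Y_{s,\gamma})$, summed over the runs contributing to $w$, where $Y_{s,\gamma}$ comes from Lemma 2 for $\rho_\gamma$. The left side of (5) is then positive and has norm at most $3+4L|S|$. Taking a square root gives a contraction $z$ satisfying (5).

It remains to solve the relation $\tilde u\prec32\cdot u^{q'}$ for each edge. Let $r=8$ for an increment and $r=1$ otherwise. By construction,
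$$\tilde u_s=\sum_\gamma(\mathrm{id}_{M_r}\otimes j_\gamma)(\rho_{\gamma'}(s)),$$
where $\gamma$ ranges over the runs that extend along this edge to a run $\gamma'$. By (8), we may apply (7) to $\mathrm{id}_{M_r}\otimes j_\gamma$ and $1_{32}\otimes j_{\gamma'}$. The resulting partial isometries have orthogonal initial projections and orthogonal final projections. Their sum is the required $W$, and its entries are contractions.

For the last assertion of (a), add a separate family of runs starting at $(q,a)$. Assign $\sigma_a$ to its empty run, and use multiplicities $1/(6\dim\sigma_a\cdot32^\ell)$. This family occupies trace at most $1/3$, so the same construction applies. Now $u^q$ contains $\sigma_a$ as a subrepresentation, so $a$ is present. ∎

## 7. Proofs of Theorems A and B

We first turn a system $\mathcal E$ into one group-ring element. Set $e=1$, and replace each other variable by the average of two new unitary variables. Define
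$$f_{\mathcal E}=K\sum_{p\in\mathcal E}p^*p, \tag{9}$$
where the integer $K\ge\varepsilon_0^{-2}$ clears all denominators.

If $\|f_{\mathcal E}(U)\|<1$, the corresponding contractions have defect less than $\varepsilon_0$. Conversely, every contraction in a finite factor is an average of two unitaries. So an exact solution in a finite factor, with $e=1$, gives a unitary zero of $f_{\mathcal E}$.

**Proof of Theorem A.** From $M$, compute a counter machine that, on input $0$, outputs $0$ if $M$ accepts, outputs $1$ if $M$ rejects, and otherwise runs forever. Add an edge labelled $-_1$ from its final vertex to a forbidden vertex.

The initial configuration is safe exactly when $M$ does not reject. If $M$ accepts, there are only finitely many runs from it. Let $\mathcal E_M$ be the resulting system, and put $f_M=f_{\mathcal E_M}$. Proposition 5 gives assertions 1 and 2. Proposition 4(a) and (b) give assertion 3. ∎

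**Proof of Theorem B.** (1) Fix a presentation of a locally universal algebra $A$. We claim that $M$ does not reject if and only if some tuple of rational points, each of norm less than $1$, has defect less than $\varepsilon_0$ for $\mathcal E_M$.

One direction is Proposition 4. For the other, embed the separable algebra generated by an exact solution into an ultrapower of $A$. Lift the solution to contractions and take a coordinate with small defect. Then shrink this tuple slightly and approximate it by rational points.

Thus the non-rejecting machines can be enumerated from the norms of the rational points. The rejecting machines form a complete computably enumerable (c.e.) set. Hence these norms compute the halting problem.

(2) Consider the universal sentence $\sup_x\max(0,1-\operatorname{def}(x))$ for $\mathcal E_M$, with $x$ ranging over contractions. If $M$ accepts, its value is $1$ in every algebra containing all $M_N(\mathbb C)$. The copies need not be unital, since $\mathcal E_M$ has no constant terms. If $M$ rejects, its value is at most $1-\varepsilon_0$ in every C\*-algebra. No computable set separates the accepting machines from the rejecting ones. ∎

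## 8. One system that defeats every computable presentation

Fix disjoint c.e. sets $E_0,E_1\subset\mathbb N$ that no computable set separates. Build a counter graph as follows.

- The vertex $q_0$ has a loop labelled $+_1$.
- An edge labelled $0_2$ leads from $q_0$ to a machine computing the identity function with domain $E_0$. Call its final vertex $q_*$.
- An edge labelled $0_2$ leads from $q_*$ to a machine that halts exactly on $E_1$. The final vertex of this machine is forbidden.

Write $\bar n=(n,0,\dots,0)$. The configuration $(q_*,\bar n)$ is reachable exactly when $n\in E_0$, and is safe exactly when $n\notin E_1$. The initial configuration is safe.

From now on, $\mathcal E$ is the system of this graph. A **near-solution** is a tuple of contractions $x$ with $\operatorname{def}(x)<\varepsilon_0$. It is *strict* if every coordinate has norm less than $1$. Define
$$P(x)=\{n:\bar n\text{ is present in }u^{q_*}\}.$$
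By Proposition 4,
$$E_0\subseteq P(x)\subseteq\mathbb N\setminus E_1. \tag{10}$$
In particular, **$P(x)$ is never computable**.

The next lemma resembles a consequence of the computable functional calculus. We prove it directly, with polynomials that do not depend on the algebra.

**Lemma 6.** From $n$ one can compute a rational $\lambda_n>0$ and finitely many rational \*-polynomials $g_{n,l}$, without constant terms, such that every near-solution $x$ satisfies
$$n\in P(x)\ \Rightarrow\ \max_l\|g_{n,l}(x)\|>\lambda_n,\qquad n\notin P(x)\ \Rightarrow\ \max_l\|g_{n,l}(x)\|<\lambda_n .$$
Moreover, two near-solutions at coordinatewise distance less than $\kappa/4$ have the same set $P$.

*Proof.* Let $h=h_{\bar n}(u^{q_*})$, a self-adjoint $d\times d$ matrix. Its norm is at least $1-\kappa/4$ if $n\in P(x)$, and at most $1-\kappa/2$ otherwise. Compute $m\ge1$ and $\lambda_n$ with
$$(1-\kappa/2)^m<\lambda_n<d^{-1}(1-\kappa/4)^m.$$
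Let the $g_{n,l}$ be the entries of $h^m$. Their largest norm lies between $\|h\|^m/d$ and $\|h\|^m$, which proves the first assertion. The second holds because $\|h\|$ is $1$-Lipschitz in $x$ for every $n$. ∎

**Proof of Theorem C.** Suppose a computably presented algebra contains a near-solution. By shrinking and approximation, it contains a near-solution $x$ consisting of rational points. Lemma 6 then decides $P(x)$, which contradicts (10). So no computably presented algebra contains a near-solution.

Take $f=f_{\mathcal E}$ as in (9). The lower bound follows, and Proposition 5 gives a zero in $\mathcal R$.

A nonzero \*-homomorphism from $C^*(F_n)/(f)$ into an ultraproduct gives an exact solution there, with $e$ a nonzero projection. Lifting it to contractions gives a near-solution in some factor of the ultraproduct. That factor cannot be computably presented. ∎

## 9. Generic and existentially closed algebras

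Let $\Xi$ be the space of C\*-seminorms $\nu$ on the free unital \*-algebra over $\mathbb Q(i)$ with generators $X_1,X_2,\dots$, subject to $\nu(1)=1$ and $\nu(X_j)\le1$. It is compact and metrizable under pointwise convergence. Write $A_\nu$ for the associated C\*-algebra. A property is *generic* if it holds for a comeager set of $\nu$.

In the game of [G], two players build $\nu$ by alternately imposing finitely many satisfiable open conditions. A property is *enforceable* if the second player can guarantee it. An algebra is enforceable if being isomorphic to it is enforceable. Generic properties are enforceable, since the second player can move into the $j$th of countably many dense open sets at turn $j$.

We use three standard facts.

1. Being e.c. is enforceable, and countable conjunctions of enforceable properties are enforceable [G, §2.1].
2. Every separable unital C\*-algebra embeds unitally in a separable e.c. one [GS].
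3. One can effectively enumerate the finite lists of rational inequalities $\nu(p)\le r$ and $\nu(p')\ge r'$ that have no solution in $\Xi$.

For the third fact, form the universal unital C\*-algebra, allowed here to be zero, on the relevant contractions subject to the upper bounds. The list is unsatisfiable exactly when one of its lower bounds, or $\|1\|\ge1$, fails in that algebra. Norms in such algebras are uniformly computable from above [F, Theorem 3.3].

**Lemma 7.** For every $Z\subseteq\mathbb N$, a generic $A_\nu$ contains no near-solution $x$ with $P(x)=Z$.

*Proof.* By Lemma 6, it suffices to exclude strict near-solutions consisting of rational polynomials in the $X_j$. There are countably many such polynomial tuples. Fix one, $x$.

Let $O\subseteq\Xi$ be the open set on which $x$ is a strict near-solution. Let $O_Z\subseteq O$ be the set on which $P(x)=Z$. By Lemma 6, $O_Z$ is relatively closed in $O$. It is therefore nowhere dense provided that its interior is empty.

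Suppose its interior is not empty. Then $O_Z$ contains a nonempty set $F$ defined by finitely many non-strict rational norm inequalities. Lemma 6 gives
$$n\in Z\iff F\cap\bigcap_l\{\nu:\nu(g_{n,l}(x))\le\lambda_n\}=\emptyset,$$
$$n\notin Z\iff F\cap\{\nu:\nu(g_{n,l}(x))\ge\lambda_n\}=\emptyset\ \text{ for every }l.$$
By fact 3, both $Z$ and its complement are c.e., so $Z$ is computable. But $Z=P(x)$ in $A_\nu$ for any $\nu\in F$. This contradicts (10). ∎

**Proof of Theorem D(1).** A generic $A_\nu$ contains a near-solution. Indeed, having a strict near-solution among the generators is an open condition. It is also dense: given finitely many conditions realized in $A$, realize them in $A\otimes_{\min}\mathcal R$, and assign unused generators to a slightly shrunken exact solution in $\mathcal R$.

If $B$ is separable, Lemma 6 shows that only countably many sets $P(x)$ arise from near-solutions in $B$. By Lemma 7, a generic $A_\nu$ realizes none of these sets. Embeddings preserve near-solutions and their sets $P$. Hence a generic $A_\nu$ does not embed in $B$. ∎

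**Proof of Theorem D(2).** Put $\varepsilon_1=\varepsilon_0/2$ and $r_+=\max(r,0)$. For tuples $x,x'$, let $u,u'$ denote their $u^{q_*}$-coordinates. With all variables ranging over contractions, define
$$\Psi(x,x')=\inf_W\max\Big(\|W^*W-1\|,\ \max_s\|Wu'_s-u_sW\|\Big),$$
$$\Phi=\inf_x\max\Big((\operatorname{def}(x)-\varepsilon_1)_+,\ \sup_{x'}\min\big((\varepsilon_1-\operatorname{def}(x'))_+,\Psi(x,x')\big)\Big).$$
We find two separable e.c. algebras in which the sentence $\Phi$ has different values.

*An algebra with $\Phi=0$.* Let $C$ be the universal unital C\*-algebra generated by a tuple of contractions $x$ with $\|p(x)\|\le\varepsilon_1$ for all $p\in\mathcal E$. By Proposition 5, $\|e\|=1$ in $C$, so $\operatorname{def}(x)\le\varepsilon_1$. Let $A_1$ be a separable e.c. algebra containing $C$ unitally.

Suppose $x'$ lies in $A_1$ and $\operatorname{def}(x')<\varepsilon_1$. There is a unital \*-homomorphism $\theta:C\to A_1$ with $\theta(x)=x'$. Represent $A_1$ faithfully and unitally on a separable Hilbert space $H$, with infinite multiplicity.

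By Voiculescu's theorem [V], a faithful unital representation of $C$ containing no nonzero compact operator absorbs every unital separable representation, up to approximate unitary equivalence. Thus $\mathrm{id}_C$ is approximately unitarily equivalent to $\mathrm{id}_C\oplus\theta$. Restricting the implementing unitaries to the second summand gives isometries $W$ with $\max_s\|Wu'_s-u_sW\|$ arbitrarily small.

So $\Psi(x,x')=0$ in $B(H)$. By existential closedness, the same holds in $A_1$. Hence $\Phi^{A_1}=0$.

*An algebra with $\Phi\ge\varepsilon_1/2$.* By Lemma 7 and fact 1, there is a separable e.c. algebra $A_2$ containing no near-solution $x$ with $P(x)=\mathbb N\setminus E_1$.

Suppose $\Phi^{A_2}<\varepsilon_1/2$. Then $A_2$ contains a near-solution $x$ such that
$$\operatorname{def}(x')\le\varepsilon_1/2\quad\Longrightarrow\quad\Psi(x,x')<\varepsilon_1/2$$
for all contraction tuples $x'$ in $A_2$.

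Let $n\notin E_1$. The configuration $(q_*,\bar n)$ is safe, so Proposition 5 gives an exact solution in $\mathcal R$ whose set $P$ contains $n$. Since $A_2$ is existentially closed in $A_2\otimes_{\min}\mathcal R$, it contains a tuple of contractions $x'$ with
$$\operatorname{def}(x')<\varepsilon_1/2,\qquad\max_l\|g_{n,l}(x')\|>\lambda_n.$$
Lemma 6 gives $n\in P(x')$, and Proposition 4(c) then gives $n\in P(x)$.

Together with (10), this shows that $P(x)=\mathbb N\setminus E_1$, contrary to the choice of $A_2$. Hence $\Phi^{A_2}\ge\varepsilon_1/2$, and $A_1$ and $A_2$ are not elementarily equivalent. ∎
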